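# Mixing of the ASEP with two open boundaries in all phases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the mixing behaviour of the asymmetric simple exclusion process (ASEP) with two open boundaries throughout its phase diagram. In the maximal current phase the mixing time is of order $N^{3/2}$, and on the coexistence line it is of order $N^2$. There is no cutoff in either case. In the high and low density phases there is cutoff, with a window of order $\sqrt N$ and an explicit Gaussian limit profile. This proves conjectures of Gantert, Nestoridi and Schmid, and of Elboim and Schmid.

## 1. Introduction

Fix $q\in[0,1)$, $\alpha,\beta>0$ and $\gamma,\delta\ge0$. In the open ASEP on $\{1,\dots,N\}$, particles jump right at rate $1$ and left at rate $q$, subject to exclusion. At site $1$ they enter at rate $\alpha$ and leave at rate $\gamma$. At site $N$ they leave at rate $\beta$ and enter at rate $\delta$. Let $\mu$ be the stationary law and
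$$d_N(t)=\max_\eta\|\mathbb P_\eta(\eta_t\in\cdot)-\mu\|_{\rm TV},\qquad t_{\rm mix}(p)=\inf\{t:d_N(t)\le p\}.$$
Put
$$a=\frac{1-q-\alpha+\gamma+\sqrt{(1-q-\alpha+\gamma)^2+4\alpha\gamma}}{2\alpha},$$
and define $b$ by the same formula from $(\beta,\delta)$. The phases are *maximal current* ($a,b\le1$), *coexistence* ($a=b>1$), *high density* ($b>\max(a,1)$) and *low density* ($a>\max(b,1)$).

### Previous results

Limit profiles are known for the closed segment (Bufetov and Nejjar [BN]) and for one open boundary (He and Schmid [HS]). Those chains are reversible. With two open boundaries the chain is not reversible, and the best results were as follows.

* For the totally asymmetric process ($q=\gamma=\delta=0$), last passage percolation gives order $N^{3/2}$ without cutoff in the maximal current phase [S, SS]. It also gives order $N^2$ without cutoff on the coexistence line, and cutoff in the high and low density phases [ES].
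* For $q>0$, Gantert, Nestoridi and Schmid [GNS] proved order $N$ in the high and low density phases, with non-matching constants.
* Ferrari and Schmid [FS] proved order $N^{3/2}$ when $a,b=1+O(N^{-1/2})$, under a Liggett-type relation between the rates. They also treat weak asymmetry, which we do not.

Conjectures 1.8 and 1.9 of [GNS] predict the cutoff time in the high density phase, and order $N^{3/2}$ without cutoff in the whole maximal current phase. Question 1.10 there asks about the coexistence line. Elboim and Schmid [ES] conjecture the answer in all three regimes. We prove these conjectures and find the limit profile where cutoff occurs.

### New results

**Theorem A.** *Let $s_N=N^{3/2}$ if $a,b\le1$, and $s_N=N^2$ if $a=b>1$. In both cases:*

1. *$\lim_{\varepsilon\downarrow0}\liminf_{N}d_N(\varepsilon s_N)=1$.*
2. *For every $\varepsilon>0$ there is $c_\varepsilon>0$ such that $d_N(k\varepsilon s_N)\le(1-c_\varepsilon)^k$ for all large $N$ and all integers $k\ge1$.*

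*Hence $t_{\rm mix}(p)\asymp s_N$ for every $p\in(0,1)$, and there is no cutoff.*

Cutoff fails because $t_{\rm mix}(1-c_\varepsilon)\le\varepsilon s_N$ with $\varepsilon$ arbitrary, while $t_{\rm mix}(1/2)\ge cs_N$.

Write $j(r)=(1-q)r(1-r)$, and let $\Phi$ be the standard normal distribution function.

**Theorem B.** *Suppose $b>\hat a:=\max(a,1)$. Put*
$$\lambda=\frac1{1+\hat a},\quad\rho=\frac b{1+b},\quad\theta=2\rho-1,\quad j_L=j(\lambda),\quad j_R=j(\rho),$$
$$T=\frac{\theta}{j_L-j_R}=\frac{(b^2-1)(\hat a+1)^2}{(1-q)(b-\hat a)(\hat ab-1)},\qquad
\sigma^2=\frac{j_L(1-2\lambda)T+j_R\big(\theta T-\frac2{1-q}\big)}{(j_L-j_R)^2}.$$
*Then $\sigma^2>0$, and for every $x\in\mathbb R$,*
$$\lim_{N\to\infty}d_N\big(TN+x\sigma\sqrt N\big)=1-\Phi(x).$$
*In the low density phase the same holds with $a$ and $b$ exchanged.*

To our knowledge, the window and the profile are new even for $q=0$.

### Method

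The maximal current phase is the hardest case. Perturbing a reservoir, as in [GNS, FS], barely changes the current there. We argue instead in three steps.

1. The stationary height function has a narrow valley of depth $M\sqrt N$ with probability at least $e^{-CM^2}$.
2. At time $\varepsilon N^{3/2}$, the number of disagreements between the extremal copies of the chain, divided by $\sqrt N$, has a tail lighter than any Gaussian. So with positive probability all copies have such a valley.
3. A deep valley erases everything outside it, and a narrow valley forgets what is inside it.

## 2. Preliminaries

Positive constants $c,C$ do not depend on $N$ and may change from line to line. We set $v=(1-q)/2=2j(1/2)$.

### 2.1 The coupling

A *height function* of a configuration $\eta$ is a function $h:\{0,\dots,N\}\to\mathbb R$ with $h(x)-h(x-1)=1-2\eta(x)$. Each position $x$ has an up clock and a down clock. Their rates are $(1,q)$ in the bulk, $(\alpha,\gamma)$ at $0$, and $(\beta,\delta)$ at $N$. An up ring replaces $h(x)$ by $1+\min_{y\sim x}h(y)$. A down ring replaces it by $-1+\max_{y\sim x}h(y)$. This is the basic coupling. The ASEP on $\mathbb Z$ is built in the same way and shares the clocks at $1,\dots,N-1$.

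For $a',b'>0$, *system $(a',b')$* has the same $q,\gamma,\delta$, and
$$\alpha'=\frac{1-q}{1+a'}+\frac\gamma{a'},\qquad\beta'=\frac{1-q}{1+b'}+\frac\delta{b'}.$$
The original chain is system $(a,b)$. If $a=0$ or $b=0$, that label refers to the original rate, which exceeds all the rates above. We couple all systems by thinning the boundary up clocks. Checking one ring at a time gives two monotonicity properties for systems $(a',b')$ and $(a'',b'')$.

* **(H)** If $a'\le a''$ and $b'\le b''$, the order $h'\ge h''$ is preserved.
* **(P)** If $a'\le a''$ and $b'\ge b''$, the order $\eta'\ge\eta''$ is preserved.

Reflecting height functions exchanges particles with holes and $a$ with $b$. We call this the *mirror symmetry*.

Let $\mathcal T$ be the time at which the empty and full configurations coalesce. By (P),
$$d_N(kt)\le\mathbb P(\mathcal T>kt)\le\mathbb P(\mathcal T>t)^k.\tag{1}$$

The *step at $x$* is the configuration $\mathbf 1_{\{\cdot\le x\}}$, with height $|\cdot-x|$. Let $G_{s,t}(x,y)$ be the height at position $y$ and time $t$ of the process started from this step at time $s$. Write $G_t=G_{0,t}$, and $G^{\mathbb Z}$ for the version on $\mathbb Z$. Since $h\le h(x)+|\cdot-x|$, every height process satisfies
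$$h_t(y)\le h_s(x)+G_{s,t}(x,y).\tag{2}$$
In particular $G$ is subadditive along space-time paths. It is also $1$-Lipschitz in $x$ and in $y$.

The Bernoulli product measure ${\rm Ber}(r)$ is stationary for system $(\frac{1-r}r,\frac r{1-r})$, because both boundary currents then equal $j(r)$. Let $\zeta^r$ be this stationary process, and $g^r$ its height with $g^r_0(0)=0$. Then
$$\mathbb Eg^r_t(x)=2j(r)t+(1-2r)x .$$
We write $\bar g^r=g^r-\mathbb Eg^r$.

### 2.2 Results we quote

**(I1)** [ACG, Appendix B, (B.1)–(B.2)]. For each $\kappa>0$ there are $c,C$ such that, for $t\ge1$, $u\ge0$ and $|y|\le(1-\kappa)2vt$,
$$\mathbb P\Big(\Big|G^{\mathbb Z}_t(0,y)-vt-\frac{y^2}{4vt}\Big|>ut^{1/3}\Big)\le Ce^{-cu}.$$

**(I2)** [AAV, BB]. Start the multi-species ASEP on $\mathbb Z$ from the identity permutation. The permutation at time $t$ has the same law as its inverse.

**(I3)** [M]. For $0<p_-<p_+<1$, the basic coupling on $\mathbb Z$ has a stationary pair $\zeta^-\le\zeta^+$ with marginals ${\rm Ber}(p_\pm)$. Up to reflection, the sites where they differ are the unused services of the following stationary queue. At each step, independently, there is an arrival with probability $p_-$ and a service with probability $p_+$. An arrival alone raises the queue length $Q$ by one. An arrival with a service uses that service and leaves $Q$ unchanged. A service alone is unused with probability $q^Q$, and otherwise lowers $Q$ by one.

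**(I4)** [BW]. If $a,b\le1$, then under $\mu$ the finite-dimensional distributions of $N^{-1/2}(h(\lfloor xN\rfloor)-h(0))$ converge to those of $X=c_0B+Y$. Here $c_0>0$, $B$ is a Brownian motion, and $Y$ is an independent continuous process. The process $Y$ is built from a Brownian excursion or meander, except that $Y=0$ when $a=b=1$, where $\mu={\rm Ber}(1/2)$.

**(I5)** [KLO, Lemma 2.4]. Consider a stationary finite Markov chain $(X_s)$ with generator $\mathcal L$. If $\mathbb E[Vf]^2\le A\,\mathbb E[-f\mathcal Lf]$ for all $f$, then $\mathbb E\sup_{s\le t}\big(\int_0^sV(X_u)\,du\big)^2\le24At$.

We also use two standard facts [L]. Translation-invariant stationary laws of the ASEP on $\mathbb Z$ are mixtures of Bernoulli measures. Information has finite speed: a chain of rings crosses distance $D$ in time $cD$ with probability at most $Ce^{-cD}$.

**Lemma 1.** *For $x\in\{0,N\}$, $\ \mathbb E\sup_{s\le t}|\bar g^r_s(x)-\bar g^r_0(x)|^2\le Ct$, uniformly for $r$ in compact subsets of $(0,1)$.*

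*Proof.* By symmetry take $x=0$. Put $V(\eta)=\eta(1)-r$. Then $\bar g^r_s(0)+2(\alpha'+\gamma)\int_0^sV(\zeta^r_u)\,du$ is a martingale with variance at most $Cs$. Let $\nabla f$ be the change in $f$ when site $1$ is changed from empty to occupied. Then $\mathbb E[Vf]=r(1-r)\mathbb E\nabla f$ and $\mathbb E[-f\mathcal Lf]\ge c\,\mathbb E(\nabla f)^2$. Apply Doob's inequality and (I5). ∎

### 2.3 A sorting lemma

Comparing the labels of second class particles with a blocking measure is a known idea; see [BS, GNS, ACH]. We need a version that allows creation at boundaries.

Let $W$ be an interval of sites. Let $\xi,\eta,\omega$ be three processes, each driven by the clocks, with initial data independent of the clocks. Assume that $\xi\le\eta\le\omega$ on $W$ at all times. Assume also that all three follow the bulk rule on every *inner* bond, meaning a bond joining two sites of $W$. Their rules elsewhere may differ. Put
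$$\Delta_s(x)=\tfrac12\big(h^\xi_s(x)-h^\omega_s(x)\big),\qquad\text{so that}\qquad\Delta_s(x)-\Delta_s(x-1)=\omega_s(x)-\xi_s(x).$$

A site $x\in W$ with $\xi_s(x)<\omega_s(x)$ is a *discrepancy*, with *label* $\Delta_s(x)$. It is *light* if $\eta_s(x)=0$ and *heavy* if $\eta_s(x)=1$. A light or heavy discrepancy is *born* if it is present at time $0$, or if it is produced at an end of $W$ by a ring not on an inner bond.

**Lemma 2.** *Let $t\ge1$ and $L\ge4$. Let $k$ be any random variable determined by $(h^\xi_s,h^\omega_s)_{s\le t}$. Outside an event of probability $Cte^{-cL}$, with $c,C$ depending only on $q$, the following hold on $[0,t]$.*

1. *If all light discrepancies are born with labels $\le k$, then light labels are always $\le k+L$.*
2. *If all heavy discrepancies are born with labels $\ge k$, then heavy labels are always $\ge k-L$.*

*Proof.* By mirror symmetry it suffices to prove part 1.

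A ring on an inner bond with one discrepancy preserves the label and type of that discrepancy. A ring at an end of $W$ preserves the label of any discrepancy that survives it. A ring on an inner bond with two discrepancies does not affect $h^\xi$ or $h^\omega$. In that case an up ring turns (heavy, light) into (light, heavy), and a down ring does the reverse.

We may therefore draw the rings of the last kind from an independent family of clocks, and condition on the trajectory of $(h^\xi,h^\omega)$. The labels lie in a translate of $\mathbb Z$. On this set, run an exclusion process $\chi$ from $\chi_0(m)=\mathbf 1_{\{m>k+L/2\}}$. Its bond $(m,m+1)$ is active only while the discrepancies labelled $m$ and $m+1$ are adjacent, and it then uses their rings.

If $q=0$, then $\chi$ never moves. If $q>0$, the product measure with odds $q^{-(m-k-L/2)}$ at $m$ is reversible for each bond separately, and gives $\chi_0$ mass at least $c$. Hence
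$$\mathbb P(\chi_s(m)\ne\chi_0(m))\le Cq^{|m-k-L/2|}.$$
The first change of $\chi$ outside $(k,k+L]$ requires a ring at a moment when an extreme label of this interval has a changed value. So $\chi$ stays unchanged outside $(k,k+L]$ up to time $t$, except with probability $Ctq^{L/2}$.

On that event, $\eta_s(x)\ge\chi_s(\Delta_s(x))$ for every discrepancy $x$. Indeed, this holds at every birth by hypothesis, and inner rings preserve it. So all discrepancies with labels above $k+L$ are heavy. ∎

## 3. Upper bounds on growth

This section holds for all boundary rates. It transfers (I1) from the line to the segment.

Fix $z$ and $\ell\ge2$ such that $z\pm\ell$ are bulk positions. Let $R_t$ be the height process on $[z-\ell,z+\ell]$ started from the step at $z$. It uses the bulk clocks, except that each endpoint uses only its up clock and its inner neighbour. Thus $R$ is the same on the line and on the segment. In both settings
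$$G_t(z,y)\le R_t(y).\tag{3}$$

**Lemma 3.** *Work on the line or on the segment, with $t\ge1$ and $L\ge4$. Outside an event of probability $Cte^{-cL}$ the following holds. Suppose that for both $x=z\pm\ell$ and all $s\le t$,*
$$\min\{G_s(z,x),G_s(x,z)\}>\max\{G_s(z,z),G_s(x,x)\}+2L.\tag{4}$$
*Then $R_s(z)=G_s(z,z)$ for all $s\le t$. If in addition $|y-z|<\ell$ and $G_t(x,y)>G_t(z,y)+2L$ for both $x$, then $R_t=G_t(z,\cdot)$ between $z$ and $y$.*

*Proof.* Let $\eta$ and $\xi$ start from the steps at $z$ and $z-\ell$. Let $W$ be the set of sites to the right of $z-\ell$. Let $\omega$ be the process on $W$ that starts like $\eta$, follows the rule of $R$ at $z-\ell$, and follows the rule of $\eta$ elsewhere. Then $\xi\le\eta\le\omega$ on $W$, and $h^\omega\ge h^\eta$.

Light discrepancies are born only at site $z-\ell+1$. By (4) their labels at birth are at most $0$. By Lemma 2, light labels stay at most $L$.

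Suppose a light discrepancy first reaches site $z$ at time $s\le t$. Then $h^\omega_s(z)=h^\eta_s(z)$. Its label is therefore $\frac12(G_s(z-\ell,z)-G_s(z,z))>L$, a contradiction. So $\omega=\eta$ on the sites $\ge z$ throughout $[0,t]$.

Let $x'$ be the rightmost light discrepancy at time $t$, if there is one. Then $h_t^\omega(x')=h_t^\eta(x')$, so $G_t(z-\ell,x')-G_t(z,x')\le2L$. This difference is nondecreasing in $x'$, so $x'<y$. Hence $\omega_t=\eta_t$ on the sites $\ge\min(y,z)$.

The mirror construction gives a process $\omega'\le\eta$. It agrees with $\eta$ on the sites $\le z+1$ throughout $[0,t]$, and on the sites $\le\max(y,z)+1$ at time $t$. The configuration of $R$ lies between $\omega'$ and $\omega$. It therefore always agrees with $\eta$ at $z$ and $z+1$, which gives the first claim. At time $t$ it agrees with $\eta$ between $z$ and $y$, which gives the second. ∎

**Lemma 4.** *For $t\ge1$ and $u\ge0$,*
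$$\mathbb P\Big(\sup_{s\le t}\big(G^{\mathbb Z}_s(0,0)-vs\big)>ut^{1/3}\Big)\le Ce^{-cu}.\tag{5}$$
*If $\ell\le vt$, then with probability at least $1-C\exp(-c\ell^2t^{-4/3})$,*
$$R_s(z)=G_s^{\mathbb Z}(z,z)\ \text{ for all }s\le t,\qquad R_t(y)=G^{\mathbb Z}_t(z,y)\ \text{ for all }|y-z|\le\ell/3.$$

*Proof.* For (5) we may take $u$ large. Choose $K$ with $2^{-K}t\in[1,2)$. Each interval $[0,s]$ is a union of dyadic subintervals of $[0,t]$, at most one from each level $k\le K$, and a remainder inside an interval of level $K$.

Allow each interval of level $k$ an excess growth of $c'u(k+1)(2^{-k}t)^{1/3}$. On the remainder, growth is at most twice the number of up rings at $0$ in its level $K$ interval, and we make the same allowance for that quantity. By (I1) and Poisson tails, some allowance is exceeded with probability at most $\sum_kC2^ke^{-cu(k+1)}\le Ce^{-cu}$. For small $c'$, subadditivity now gives (5).

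Put $A=\ell^2/(4vt)$. We claim that
$$\mathbb P\Big(\inf_{s\le t}\big(G^{\mathbb Z}_s(0,\ell)-vs\big)<A-ut^{1/3}\Big)\le Ce^{-cu}.\tag{6}$$
Stop at the first time this level is reached. By (2), (5) and the strong Markov property, with conditional probability at least $1/2$ we then have $G^{\mathbb Z}_t(0,\ell)-vt\le A-(u-C)t^{1/3}$. So (6) follows from (I1).

For the last assertion we may assume that $A/t^{1/3}$ is large. Apply (5), (6) and (I1) with $ut^{1/3}=A/20$. They give the hypotheses of Lemma 3 with $L=A/20$ and $y=z\pm\lfloor\ell/3\rfloor$. The total error is at most $Ce^{-cA/t^{1/3}}+Cte^{-cA}$, which has the required form. ∎

**Proposition 5.** *There are $u_0,c,C$ with the following property. Let $J\subset[0,N]$ be an interval of length $\ell$. If $u_0\le u\le\ell^{1/40}$ and $\ell^{3/2}/u\le t\le\ell^{3/2}$, then*
$$\mathbb P\Big(\max_{x,y\in J}G_t(x,y)-vt>Cu\sqrt\ell\Big)\le e^{-cu^{4/3}}.\tag{7}$$
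*Moreover, for all $x$ and $1\le t\le N^{3/2}$,*
$$\mathbb E\big(G_t(x,x)-vt\big)^+\le Ct^{1/3}.\tag{8}$$

*Proof. Step 1: two points away from the boundary.* Suppose that $u_0\le u\le n^{1/10}$ and $n^{3/2}/(2u)\le t\le2n^{3/2}$. Suppose that $|x-y|\le n$, and that $x,y$ are at distance at least $n/4$ from $0$ and $N$. We show that
$$\mathbb P\big(G_t(x,y)-vt>Cu\sqrt n\big)\le e^{-cu^{4/3}}.\tag{9}$$

Go from $x$ to $y$ in $m=\lceil u\rceil$ steps, each of duration $s=t/m$ and length $d_i\le2n/m$. Apply (3) and Lemma 4 to each step, with radius $\lfloor n/5\rfloor\le vs$. Since $s\le2n^{3/2}/u$, outside an event of probability $Cme^{-cu^{4/3}}$ the value $G_t(x,y)$ is at most the sum of the $m$ corresponding values of $G^{\mathbb Z}$.

Write these values as $vs+d_i^2/(4vs)+X_i$. We have $\sum_id_i^2/(4vs)\le n^2/(vt)\le Cu\sqrt n$. The $X_i$ are independent, and (I1) gives $\mathbb E\exp(cX_i/s^{1/3})\le C$. Hence
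$$\mathbb P\Big(\sum_iX_i>u\sqrt n\Big)\le C^m\exp\big(-cu\sqrt n/s^{1/3}\big)\le C^me^{-cu^{4/3}}.$$
This proves (9) if $u_0$ is large.

*Step 2: chaining.* Choose $K$ with $2^{-K}\ell\in[\sqrt\ell,2\sqrt\ell)$. For $x\in J$, let $x_k$ be the rounded midpoint of the level $k$ dyadic subinterval of $J$ that contains $x$. Replacing $x,y$ by $x_K,y_K$ changes $G_t(x,y)$ by at most $4\sqrt\ell$. Follow the path
$$x_K,\dots,x_1,\ x_0=y_0,\ y_1,\dots,y_K.$$
Give each of the two steps between levels $k-1$ and $k$ a duration $t_k$ proportional to $2^{-3k/2}$, with $\sum_{k=1}^Kt_k=t/2$. Then $t_k/(2^{-3k/2}t)\in[\frac12,2]$.

So (9) applies to these steps with $n=2^{-k}\ell$ and with $ku$ in place of $u$. There are $2^{k+1}$ possible steps at level $k$. Since $\sum_kku\sqrt{2^{-k}\ell}\le Cu\sqrt\ell$ and $\sum_k2^{k+1}e^{-c(ku)^{4/3}}\le e^{-c'u^{4/3}}$, we obtain (7).

For (8), take $\ell=\lceil t^{2/3}\rceil$ and integrate (7). Beyond $u=\ell^{1/40}$, use Cauchy–Schwarz and the fact that $G_t(x,x)$ is at most twice the number of up rings at $x$. ∎

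## 4. The maximal current phase

Throughout this section $a,b\le1$.

### 4.1 Lower bounds on growth

**Lemma 6.** *For continuous $f:[0,1]\to\mathbb R$, let*
$$p_f(\varepsilon)=\limsup_N\ \sup_{h_0\ge\sqrt Nf(\cdot/N)}\mathbb P\Big(h_s(x)-vs\le\sqrt N\big(f(x/N)-1\big)\text{ for some }x\text{ and some }s\le\varepsilon N^{3/2}\Big).$$
*Then $p_f(\varepsilon)\to0$ as $\varepsilon\downarrow0$.*

*Proof.* Put $g=g^{1/2}$ and $t=\varepsilon N^{3/2}$. Let $E$ be the event that $g_s(x)-vs\le g_0(x)-\sqrt N/3$ for some $x$ and some $s\le t$. We first show that $\limsup_N\mathbb P(E)\to0$ as $\varepsilon\downarrow0$.

The variable $g_{2t}(x)-2vt-g_0(x)$ has mean zero. By (2) and (8), its $L^1$ norm is at most $C\varepsilon^{1/3}\sqrt N$. Both $g_0$ and $g_{2t}$ have simple random walk increments. Using a fine fixed grid and the modulus of continuity of these walks, we get
$$\lim_{\varepsilon\downarrow0}\limsup_N\mathbb P\Big(\max_x|g_{2t}(x)-2vt-g_0(x)|\ge\sqrt N/6\Big)=0.$$
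On $E$, stop at the first time $s$ at which some $x$ is a witness. By (2) and (8), with conditional probability at least $1/2$,
$$g_{2t}(x)-2vt\le g_0(x)-\sqrt N/3+C\varepsilon^{1/3}\sqrt N.$$
This proves the claim about $E$.

Let $B$ be the event that $|g_0(x)-\sqrt N(f(x/N)-f(0))|\le\sqrt N/3$ for all $x$. It is independent of the clocks, and $\liminf_N\mathbb P(B)>0$ by Donsker's theorem. On $B$, property (H) gives $h_s\ge g_s+\sqrt N(f(0)-\frac13)$ for all $s$. So the event in the lemma cannot occur on $B\setminus E$. Its probability is therefore at most $\mathbb P(E)/\mathbb P(B)$. ∎

Let $F_t$ be the height process started from a function with values in $\{-1,0\}$, and put
$$O_t=\max_{x,y}G_t(x,y)-\min_yF_t(y).$$
Let $D_t$ be the number of sites at which the processes started from the empty and full configurations differ. It is nonincreasing in $t$. Since $G_t(x,\cdot)\ge F_t$,
$$D_t=\tfrac12\big[G_t(0,N)-G_t(0,0)+G_t(N,0)-G_t(N,N)\big]\le O_t.$$

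**Lemma 7.** *There are a constant $C_1$ and a function $\psi(u)\to\infty$ such that, for large integers $u$ and all $\varepsilon>0$,*
$$\limsup_N\mathbb P\big(O_{N^{3/2}/u}>C_1u\sqrt N\big)\le e^{-u\psi(u)},\tag{10}$$
$$\limsup_N\mathbb P\big(D_{\varepsilon N^{3/2}}>C_1u\sqrt N\big)\le e^{-\lfloor\varepsilon u\rfloor u\psi(u)}.\tag{11}$$

*Proof.* Put $t=N^{3/2}/u$. The process $\min_yF_s(y)-vs$ has jumps of size at most $2$. To reach $-2u\sqrt N$ by time $t$, it must drop by $\sqrt N$ on $u$ successive occasions. By the strong Markov property and Lemma 6 with $f=0$, this has limiting probability at most $p_0(1/u)^u$. Together with (7), this bounds the left side of (10) by $p_0(1/u)^u+e^{-cu^{4/3}}$, which proves (10).

For (11), take $\lfloor\varepsilon u\rfloor$ disjoint time intervals of length $t$ in $[0,\varepsilon N^{3/2}]$. By (P), $D_{\varepsilon N^{3/2}}$ is at most each of the corresponding independent copies of $O_t$. ∎

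### 4.2 A deep valley erases its exterior

Let $I=(y_-,y_+)$ with integers $0<y_-<y_+<N$. We say that $\eta$ has a *valley of depth $M$ in $I$* if its height satisfies
$$\min_{x\notin I}h(x)\ge\min_xh(x)+M\sqrt N.$$
Let $\eta^I$ equal $\eta$ on the sites $y_-+1,\dots,y_+$. Let it be full to their left and empty to their right.

**Lemma 8.** *For each $\varepsilon>0$ there is $M(\varepsilon)$ such that the following holds for large $N$, uniformly in $I$ and $\eta$. If $\eta$ has a valley of depth $M(\varepsilon)$ in $I$, then $\eta$ and $\eta^I$ coalesce by time $\varepsilon N^{3/2}$ with probability at least $0.99$.*

*Proof.* Choose an integer $u\ge1/\varepsilon$ for which the bound in (10) is below $0.001$. Put $t=N^{3/2}/u$ and $M(\varepsilon)=C_1u+2$.

Let $\omega$ be $\eta$ with the sites $\le y_-$ filled. Let $\xi$ be $\eta$ with the sites $>y_-$ emptied. Make all three heights agree at $y_-$. Light discrepancies then start with labels $\le0$, and none is born later.

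We have $h^\xi_0\ge\min h+M(\varepsilon)\sqrt N$ and $\min h^\omega_0=\min h$. By (H) and (2),
$$2\Delta_t(0)\ge M(\varepsilon)\sqrt N-O_t.$$
If $O_t\le C_1u\sqrt N$, every label present at time $t$ therefore exceeds $\sqrt N$. Lemma 2 with $L=\sqrt N$ then gives $\omega_t=\eta_t$, outside an event of probability $o(1)$.

By mirror symmetry, the same holds for the configuration $\omega'$ obtained from $\eta$ by emptying the sites $>y_+$. Finally, $\omega'\le\eta^I\le\omega$. ∎

### 4.3 A narrow valley forgets its interior

Put $z=\lfloor N/2\rfloor$ and $z_\pm=z\pm\lfloor wN\rfloor$, where $0<w\le1/100$. The next proof sandwiches a process between two stationary ones, an idea used for last passage percolation in [BBS].

**Lemma 9.** *Fix $\varepsilon>0$ and put $t=\varepsilon N^{3/2}$. On $\mathbb Z$, let $P_N(w)$ be the probability that the processes started from the steps at $z_-$ and $z_+$ differ at time $t$ somewhere in $(z-N,z+N]$. Then $\lim_{w\downarrow0}\limsup_NP_N(w)=0$.*

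*Proof.* Translate $z$ to $0$ and put $n=\lfloor wN\rfloor$. Let $\eta^x$ be the process started from the step at $x$. In the multi-species process, the event says that a colour from $(-n,n]$ occupies a site of $(-N,N]$. By (I2), $P_N(w)$ is also the probability that $\eta_t^{-N}$ and $\eta^N_t$ differ somewhere in $(-n,n]$.

Take the pair $\zeta^\pm$ from (I3) with $p_\pm=\frac12\pm K/\sqrt N$. We claim that
$$\zeta^-_t\le\eta^{-N}_t\le\eta^N_t\le\zeta^+_t\quad\text{on }(-N,N],\tag{12}$$
with probability tending to $1$ as $N\to\infty$ and then $K\to\infty$.

By symmetry it suffices to prove the last inequality. Apply Lemma 2 with $\eta=\zeta^+$. Let $\omega_0$ be $\zeta_0^+$ with the sites $\le N$ filled, and let $\xi_0$ be $\zeta^+_0$ with the sites $>N$ emptied. Make all initial heights vanish at $N$. Light discrepancies then start with labels $\le0$.

Below, $O_{\mathbb P}$ denotes a bound in probability that is uniform in $K$. By (2) and (I1),
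$$h^\omega_t(-N)\le h_0^\omega(2N)+G^{\mathbb Z}_t(2N,-N)=vt-2K\sqrt N+O_{\mathbb P}(\sqrt N).$$
Let $g$ be the height of a stationary ${\rm Ber}(1/2)$ process whose configuration starts below $\zeta^+_0$, with $g_0(N)=0$. Then $h^\xi\ge g$. The variable $g_t(-N)-g_0(-N)-vt$ has mean zero, and its positive part has mean $O(t^{1/3})$ by (2) and (I1). Hence $h^\xi_t(-N)\ge vt-O_{\mathbb P}(\sqrt N)$.

So $\Delta_t(-N)\ge\sqrt N$ with high probability when $K$ is large. Lemma 2 then gives $\eta^N_t\le\omega_t=\zeta_t^+$ to the right of $-N$. This proves (12).

It remains to bound the probability of an unused service in $2n$ steps of the queue. By detailed balance, the stationary law of $Q$ is proportional to
$$\frac{\varrho^k}{\prod_{i=1}^k(1-q^i)},\qquad\varrho=\frac{p_-(1-p_+)}{p_+(1-p_-)}.$$
Each value of $Q$ thus has probability at most $C(1-\varrho)\le CK/\sqrt N$.

Put $m=w^{1/3}\sqrt N$. The queue starts below $2m$ with probability at most $CKw^{1/3}+o(1)$. Until the first unused service it is a random walk with drift $-2K/\sqrt N$. For small $w$, Kolmogorov's inequality shows that this walk falls by $m$ within $2n$ steps with probability at most $Cw^{1/3}$. An unused service at queue length at least $m$ has probability at most $2nq^m=o(1)$. Let $N\to\infty$, then $w\downarrow0$, then $K\to\infty$. ∎

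**Lemma 10.** *For each $\varepsilon>0$ there is $w>0$ such that, for large $N$, the open ASEPs started from the steps at $z_-$ and $z_+$ coalesce by time $\varepsilon N^{3/2}$ with probability at least $0.9$.*

*Proof.* Put $M=M(\varepsilon/2)+2$, $\ell=\lfloor N/5\rfloor$ and $B=\{y:|y-z|\le N/20\}$. Let $S$ consist of the six points $z_\pm$, $z_\pm-\ell$ and $z_\pm+\ell$. For $t=\varepsilon'N^{3/2}$ define
$$\varphi_\pm(y)=N^{-1/2}\big(G_t(z_\pm,y)-vt\big),$$
and define $\varphi^{\mathbb Z}_\pm$ in the same way from $G^{\mathbb Z}$. Let $R^\pm$ be the processes of Section 3 with centres $z_\pm$ and radius $\ell$.

Choose $\varepsilon'\le\varepsilon/2$ small, and then $w$ small. For large $N$, the following hold together with probability at least $0.95$.

* (a) $G_s(x,x)-vs\le\sqrt N$ for $x\in S$ and $s\le t$. Also $R^\pm_t=G_t^{\mathbb Z}(z_\pm,\cdot)$ on $B$.
* (b) $G_s(x,y)-vs\ge(M+5)\sqrt N$ for $x\in S$, $|y-x|\ge N/30$ and $s\le t$.
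* (c) $|\varphi^{\mathbb Z}_\pm(z)|\le\frac12$, and $\varphi^{\mathbb Z}_+-\varphi^{\mathbb Z}_-$ is constant on $B$.

Here (a) follows from (3) and Lemma 4. For (b), apply Lemma 6 to three functions $f$. Each vanishes within distance $0.011$ of one of the points $0.3$, $0.5$, $0.7$, and equals $M+6$ beyond distance $0.02$ from it. Both (a) and (b) are uniform in $w\le1/100$. With $\varepsilon'$ fixed, (c) follows for small $w$ from (I1) and Lemma 9.

By (a) and (3), $\varphi_\pm\le\varphi_\pm^{\mathbb Z}$ on $B$. By (a) and (b), condition (4) holds on the segment for both centres, with $L=\sqrt N$. So, outside an event of probability $o(1)$, Lemma 3 gives
$$y\in B,\ \ \varphi_\pm(y)\le M+2\quad\Longrightarrow\quad\varphi_\pm=\varphi^{\mathbb Z}_\pm\text{ between }z_\pm\text{ and }y.\tag{13}$$

Let $I=(y_-,y_+)$ be the smallest open interval with integer endpoints that contains $\{y\in B:\varphi_+^{\mathbb Z}(y)\le M\}$. It contains $z$ by (c). Its endpoints lie in $B$ by (b).

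By (c), both functions $\varphi_\pm^{\mathbb Z}$ are at most $M+2$ at both endpoints of $I$. So (13) gives $\varphi_\pm=\varphi^{\mathbb Z}_\pm$ on $[y_-,y_+]$. By (c) again, the two open configurations agree on the sites $y_-+1,\dots,y_+$.

For $y\notin I$ and each sign, either $\varphi_\pm(y)>M+2$, or else $y\in B$ and $\varphi_\pm(y)=\varphi_\pm^{\mathbb Z}(y)\ge M-1$. Also $\varphi_\pm(z)\le\frac12$. So at time $t$ both configurations have a valley of depth $M(\varepsilon/2)$ in $I$, and they have the same $\eta^I$. Apply Lemma 8 to each of them, starting at time $t$. ∎

### 4.4 Valleys in equilibrium

Fix $w$. Let $V_M$ be the event that $h(x)\ge h(z)+M\sqrt N$ for all $x\notin(z_-,z_+)$.

**Lemma 11.** *There is $C_w$ such that $\liminf_N\mu(V_M)\ge e^{-C_wM^2}$ for all $M\ge1$.*

*Proof.* With $X$ as in (I4), let $A$ be the event that $X(x)\ge X(\frac12)+M+3$ whenever $|x-\frac12|\ge w/2$. With probability bounded below, both $B$ and $Y$ are uniformly bounded by a fixed constant. A piecewise linear Cameron–Martin shift of $B$ of size $O(M)$ then gives $\mathbb P(A)\ge e^{-C_wM^2}$.

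We use the dynamics to pass from finitely many points to all points. Fix a large integer $n$. Put $y_i=\lfloor iN/n\rfloor$, $\ell=\lceil N/n\rceil$ and $t=\ell^{3/2}$, and run the stationary chain. We have three estimates.

* By (I4), with probability at least $\mathbb P(A)-o(1)$, we have $h_t(y_i)\ge h_t(z)+(M+2)\sqrt N$ whenever $|i/n-\frac12|\ge w/2$.
* By (2), and (7) with $u=c\sqrt n$, we have $h_0(x)\ge h_t(y_i)-vt-\sqrt N$ for all $i<n$ and $x\in[y_i,y_{i+1}]$, except with probability $ne^{-cn^{2/3}}$.
* We have $h_t(z)-vt\ge h_0(z)-\sqrt N$, except with probability $C/\sqrt n$.

For the last estimate, comparison with $g^{1/2}$ through (H) shows that the stationary current is at least $j(1/2)$. So $h_t(z)-vt-h_0(z)$ has nonnegative mean. Its positive part has mean at most $C\sqrt\ell$ by (8), and hence so does its negative part.

For large $n$, the three events together imply $h_0\in V_M$. Let $N\to\infty$ and then $n\to\infty$. ∎

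### 4.5 Proof of Theorem A for $a,b\le1$

*Part 2.* Fix $\varepsilon$. Take $w$ from Lemma 10, and put $I=(z_-,z_+)$ and $t=\varepsilon N^{3/2}$. Run the empty, full and stationary copies together. With $M=M(\varepsilon)+2C_1u$, consider the event that at time $t$ the stationary copy lies in $V_M$ and $D_t\le C_1u\sqrt N$. By Lemma 11 and (11), its probability has lower limit at least
$$e^{-C_w(M(\varepsilon)+2C_1u)^2}-e^{-\lfloor\varepsilon u\rfloor u\psi(u)}.$$
Since $\psi(u)\to\infty$, we can fix $u$ so that this is positive.

Height differences within the three copies agree up to $2D_t$. So on this event both extremal copies have a valley of depth $M(\varepsilon)$ in $I$. By Lemma 8, each coalesces with its own $\eta^I$ within a further time $t$, with probability at least $0.99$. Both configurations $\eta^I$ lie between the steps at $z_-$ and $z_+$. By Lemma 10, these steps coalesce in the same time with probability at least $0.9$.

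Hence $\liminf_N\mathbb P(\mathcal T\le2\varepsilon N^{3/2})>0$ for every $\varepsilon>0$. Now use (1).

*Part 1.* Start from the empty configuration, which is the step at $0$. Fix $M$ and put $t=\varepsilon N^{3/2}$. By Lemma 6 and (8), $h_t(N)-h_t(0)\ge M\sqrt N$ with probability tending to $1$ as $N\to\infty$ and then $\varepsilon\downarrow0$. Under $\mu$, the variable $(h(N)-h(0))/\sqrt N$ is tight by (I4). Let $M\to\infty$. ∎

## 5. The coexistence line

The following criterion refines the current comparison of [GNS]. It holds for all boundary rates.

**Lemma 12.** *Let $\xi$ be system $(a',b')$ with $a'\ge a$ and $b'\le b$, started from the step at $0$. Let $0\le s\le t-1$ and $L\ge4$, and let $G$ refer to system $(a,b)$. Outside an event of probability $Cte^{-cL}$,*
$$h^\xi_t(0)\ge h^\xi_s(N)+G_{s,t}(N,0)+2L\quad\Longrightarrow\quad\mathcal T\le t.$$

*Proof.* At time $s$, start two copies of system $(a,b)$: a copy $\eta$ from $\xi_s$, and a copy $\omega$ from the full configuration with $h^\omega_s(N)=h^\xi_s(N)$. By (P), every copy started at time $0$ lies between $\eta$ and $\omega$ from then on.

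Light discrepancies start with labels $\le0$, and none is born later. The hypothesis says that $\Delta_t(0)\ge L$, so all labels at time $t$ exceed $L$. By Lemma 2, $\eta_t=\omega_t$. ∎

### Proof of Theorem A for $a=b>1$

Put $\lambda=1/(1+a)$, $\rho=1-\lambda$, $\theta=\rho-\lambda$ and $t=\varepsilon N^2$.

*Part 2.* We may assume that $\varepsilon$ is small. Let $\mathbb Q$ be the law on $[0,t]$ of the clocks of system $(a,b_N)$, where $b_N=a+K/N$. Put $\rho_N=b_N/(1+b_N)$.

Apply Lemma 12 to this system with $s=0$, $L=N$ and $(a',b')=(a,1/a)$. We have $h_0^\xi(N)=N$. By (H),
$$h^\xi_t(0)\ge g^\lambda_t(0),\qquad G_t(N,0)\le g^{\rho_N}_t(0)+N.$$
So it suffices that $g_t^\lambda(0)-g_t^{\rho_N}(0)\ge4N$. This variable has mean $2(j(\rho)-j(\rho_N))t\ge cK\varepsilon N$, which is at least $5N$ if $K=K(\varepsilon)$ is large. Its variance is at most $C\varepsilon N^2$ by Lemma 1. Hence $\mathbb Q(\mathcal T\le t)\ge1/2$ for large $N$.

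The laws $\mathbb Q$ and $\mathbb P$ differ only in the rate of one Poisson clock, and that rate differs by $O(K/N)$. Thus $\mathbb E[(d\mathbb Q/d\mathbb P)^2]\le e^{C\varepsilon K^2}$. Cauchy–Schwarz gives $\mathbb P(\mathcal T\le t)\ge\frac14e^{-C\varepsilon K^2}$. Now use (1).

*Part 1.* Fix $r\in(0,1)$ and put $y=\lfloor rN\rfloor$. Take $\xi=\zeta^\lambda$ and $\omega=\zeta^\rho$, ordered at time $0$, with heights shifted to agree at $y$. Start the original chain $\eta$ equal to $\xi_0$ on the sites $\le y$ and equal to $\omega_0$ elsewhere. Then $\xi\le\eta\le\omega$ by (P).

Initially light labels are $\le0$ and heavy labels are $>0$. Later, light discrepancies are born only at site $1$, and heavy ones only at site $N$.

Fix a small $\kappa>0$, and recall that $j(\lambda)=j(\rho)$. By Lemma 1 and the law of large numbers, with probability at least $1-C\varepsilon/\kappa^2-o(1)$ we have
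$$|\Delta_s(x)-\theta(x-y)|\le\kappa N$$
for $x\in\{0,N\}$ and all $s\le t$, and also for all $x$ at $s=t$. In that case both parts of Lemma 2 apply with $k=0$ and $L=\sqrt N$. So $\eta_t=\xi_t$ to the left of $y-2\kappa N/\theta$, and $\eta_t=\omega_t$ to the right of $y+2\kappa N/\theta$. The density of $\eta_t$ is then within $C\kappa$ of $\lambda r+\rho(1-r)$, except with probability $o(1)$.

Take $m$ different values of $r$, and $\kappa$ so small that the $m$ density windows are disjoint. One of the windows has $\mu$-probability at most $1/m$. Hence
$$\liminf_Nd_N(\varepsilon N^2)\ge1-1/m-C\varepsilon/\kappa^2.$$
Let $\varepsilon\downarrow0$ and then $m\to\infty$. ∎

## 6. The high density phase

We prove Theorem B. The low density case follows by mirror symmetry. Fix $x_0\in\mathbb R$ and put
$$t=TN+x_0\sigma\sqrt N,\qquad\tau=\frac N{2v\theta},\qquad b_0=\frac1{2b}.$$
Since $0<j_L-j_R\le v\theta^2/2$, we have $TN\ge4\tau$. In particular $\sigma^2>0$.

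Write $X\preceq Y$ if $\mathbb E(X-Y)^+=o(\sqrt N)$. Write $X\approx Y$ if $X-Y=o_{\mathbb P}(\sqrt N)$. We will use the following observation:
$$X\preceq Y\ \text{ and }\ \mathbb EX=\mathbb EY\quad\Longrightarrow\quad X\approx Y.\tag{14}$$

### 6.1 Growth along characteristics and boundaries

**Lemma 13.** *Fix a system and $\kappa>0$. If $s\le N/\kappa$ and $\kappa N\le|x-y|\le(1-\kappa)2vs$, then*
$$G_s(x,y)\preceq vs+\frac{(x-y)^2}{4vs}.$$

*Proof.* Move $x$ and $y$ towards each other by $\lceil N^{1/4}\rceil$, at a cost $O(N^{1/4})$. Travel between the new points at constant speed. Cut the path into steps whose lengths are comparable to a small fixed multiple of their distance from $\{0,N\}$. There are $O(1)$ steps at each dyadic distance.

By finite speed of propagation, $G=G^{\mathbb Z}$ on every step, except with probability $Ce^{-cN^{1/4}}$. This exceptional event contributes $o(1)$ to the expectation. By (I1), the errors on the steps have total $L^1$ norm $O\big(\sum_{2^k\le N}2^{k/3}\big)=O(N^{1/3})$. Subadditivity completes the proof. ∎

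When $|x-y|=2v\theta s$, the bound equals $2j_Rs+\theta|x-y|$. In particular,
$$G_\tau(0,N)\preceq2j_R\tau+\theta N,\qquad G_{t-\tau,t}(N,0)\preceq2j_R\tau+\theta N.\tag{15}$$

The next proof expresses a current through a sum of Bernoulli variables, in the spirit of [FF].

**Lemma 14.** *On an enlarged probability space there are centred variables $Y^L,Y^R$ such that*
$$G_t(0,0)\preceq2j_Lt+Y^L\quad\text{in all systems }(a',b')\text{ with }a'\ge a,\ b'\ge b_0,$$
$$G_{\tau,t-\tau}(N,N)\preceq2j_R(t-2\tau)+Y^R\quad\text{in the systems }(a,b)\text{ and }(1/b,b).$$
*The pair $(Y^L,Y^R)/(2\sqrt N)$ converges to independent centred Gaussians, with variances $j_L(1-2\lambda)T$ and $j_R\big(\theta T-\frac2{1-q}\big)$.*

*Proof.* Split $[\tau,t-\tau]$ into $m$ pieces of equal duration $s$, where $m$ is large and fixed. Put $x=N-\lfloor2v\theta s\rfloor$.

On one piece, run system $(\min(a,1/b),b)$ from the full configuration, and call its kernel $G'$. By (H), $G'$ dominates both kernels in the statement. By (P), its configuration dominates a stationary copy $\zeta$ of system $(1/b,b)$, which we start afresh on each piece. Therefore
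$$G'_s(N,N)\le G'_s(N,x)+\sum_{y>x}\big(1-2\zeta_s(y)\big)\preceq2j_Rs+2\sum_{y>x}\big(\rho-\zeta_s(y)\big),$$
by Lemma 13.

Let $Y^R$ be the sum of the last terms over all pieces. Then $Y^R/2$ is a sum of $2v\theta(t-2\tau)+O(1)$ independent centred Bernoulli variables, each of variance $\rho(1-\rho)$. This gives its limit law.

If $a>1$, the mirror argument with system $(a,b_0)$ defines $Y^L$. If $a\le1$, take $Y^L=0$ and use (8) for system $(a,b_0)$.

For large $m$, finite speed of propagation shows that $Y^L$ and $Y^R$ agree with high probability with functions of the clocks and auxiliary data in disjoint halves of the segment. So they are asymptotically independent. ∎

Let $\xi$ be system $(\hat a,b_0)$, started from the step at $0$. By (H), $h^\xi\ge g^r$ for $r=\lambda$ and for all $r$ close to $1-\rho$. Combining (2), (14), (15) and Lemma 14 gives
$$h^\xi_t(0)\approx g^\lambda_t(0)\approx2j_Lt+Y^L,\tag{16}$$
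$$g_\tau^{1-\rho}(N)\approx2j_R\tau+\theta N,\tag{17}$$
$$G_{\tau,t}(N,0)\preceq2j_R(t-\tau)+\theta N+Y^R\approx g_t^\rho(0)-g^\rho_\tau(N).\tag{18}$$

Define
$$Z=2(j_L-j_R)t-2\theta N+Y^L-Y^R.$$
By Lemma 14, $Z/\big(2(j_L-j_R)\sigma\sqrt N\big)$ converges to a Gaussian with mean $x_0$ and variance $1$. We show that the sign of $Z$ decides whether the chain has mixed.

### 6.2 Upper bound

By (15), (16) and (18),
$$h^\xi_t(0)-h^\xi_\tau(N)-G_{\tau,t}(N,0)\ge Z-o_{\mathbb P}(\sqrt N).$$
Lemma 12 with $s=\tau$ and $L=N^{1/4}$ gives $\limsup_Nd_N(t)\le1-\Phi(x_0)$.

### 6.3 Lower bound

Fix $\kappa>0$ and put $n=\lfloor\kappa\sqrt N\rfloor$. Let $A$ be the event that $h(0)-h(n)\ge\theta n/2$.

**Step 1: $\mu(A)\to1$.** If $ab\le1$, then $\mu$ dominates ${\rm Ber}(\rho)$ by (P), and the claim follows.

If $ab>1$, then ${\rm Ber}(\lambda)\le\mu\le{\rm Ber}(\rho)$ by (P), and the stationary current is at most $j_R$ by (H). Average the shifts of $\mu$ by $1,\dots,n$. Any local limit is translation invariant and stationary on $\mathbb Z$. It is therefore a mixture of ${\rm Ber}(r)$ with $r\in[\lambda,\rho]$, and its current is at most $j_R$.

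Since $j>j_R$ on $[\lambda,\rho)$, the limit is ${\rm Ber}(\rho)$. So the mean density on $\{1,\dots,n\}$ tends to $\rho$. As $\mu\le{\rm Ber}(\rho)$, this density also converges in probability, and the claim follows.

**Step 2: labels at the right end.** Let $\eta$ be system $(\hat a,b)$ started from the step at $0$, and let $\omega=\zeta^\rho$. Then $\xi\le\eta\le\omega$ and $2\Delta=h^\xi-g^\rho$. Heavy discrepancies are born only at site $N$. Their labels at birth are therefore at least $k:=\min_{s\le t}\Delta_s(N)$. We claim that
$$2k\ge U-o_{\mathbb P}(\sqrt N),\qquad\text{where }U=2j_R\tau+\theta N-g^\rho_\tau(N).\tag{19}$$

Fix $\varepsilon>0$. For $|s-\tau|\le\varepsilon N$, use $h^\xi\ge g^{1-\rho}$. By (17), $g^{1-\rho}_\tau(N)-g_\tau^\rho(N)\approx U$. Since $j(1-\rho)=j(\rho)$, Lemma 1 shows that the oscillation of $g^{1-\rho}_s(N)-g_s^\rho(N)$ over this time window has $L^2$ norm at most $C\sqrt{\varepsilon N}$.

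For $|s-\tau|>\varepsilon N$, use $h^\xi\ge g^r$ with $r=1-\rho+e$. A direct computation gives
$$\mathbb E\big[g^r_s(N)-g^\rho_s(N)\big]=2\theta N+4v\theta e(s-\tau)-4ve^2s.$$
Take $|e|$ small and fixed, and give $e$ the sign of $s-\tau$. The mean is then at least $2\theta N+cN$, with $c=c(\varepsilon)>0$. By Lemma 1 the fluctuations are $O_{\mathbb P}(\sqrt N)$, uniformly in $s\le t$. Also $U=2\theta N+O_{\mathbb P}(\sqrt N)$. So $2\Delta_s(N)>U$ at all these times with high probability. Letting $\varepsilon\downarrow0$ proves (19).

**Step 3: labels at the left end.** We claim that
$$\max_{s\le t}2\Delta_s(0)\approx2\Delta_t(0)\approx Z+U.\tag{20}$$
The second relation follows from (16) and (18).

For the first, note that $\xi\le\zeta^\lambda$ and that these two processes have the same left boundary. So $h^\xi_s(0)-g^\lambda_s(0)$ starts at $0$ and is nondecreasing. By (16) it is $o_{\mathbb P}(\sqrt N)$, uniformly in $s\le t$.

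It remains to consider $g^\lambda_s(0)-g^\rho_s(0)$, which has drift $2(j_L-j_R)>0$. By Lemma 1 its fluctuations on $[0,t]$ are $O_{\mathbb P}(\sqrt N)$. So with high probability its maximum is attained in $[t-N^{3/4},t]$. On that interval its centred increments are $O_{\mathbb P}(N^{3/8})$, again by Lemma 1. This proves (20).

**Step 4: conclusion.** Work on the event $\{Z\le-4\kappa\sqrt N\}$, and discard events of probability $o(1)$. By (19) and (20), for all $s\le t$,
$$\Delta_s(n)\le\Delta_s(0)+n<k-N^{1/4}.$$
By part 2 of Lemma 2, no heavy discrepancy visits the sites $\le n$ before time $t$. So $\eta=\xi$ on these sites throughout $[0,t]$, and therefore $h^\eta_t(n)=h_t^\xi(n)$.

Let $h$ be the height of the original chain started from the step at $0$. By (H),
$$h_t(n)\ge h_t^\eta(n)=h^\xi_t(n)\ge g_t^\lambda(n)\approx g^\lambda_t(0)+(1-2\lambda)n.$$
On the other hand, $h_t(0)\le g^\lambda_t(0)+o_{\mathbb P}(\sqrt N)$ by Lemma 14 and (16). Since $\lambda\le1/2$, the chain is not in $A$ at time $t$.

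Together with Step 1, this gives $d_N(t)\ge\mathbb P(Z\le-4\kappa\sqrt N)-o(1)$. Let $N\to\infty$ and then $\kappa\downarrow0$. We obtain $\liminf_Nd_N(t)\ge1-\Phi(x_0)$, which completes the proof of Theorem B. ∎
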